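\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\eps{\varepsilon}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Exp{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\1{{\mathbf 1}}
\def\re{{\mathrm e}}
\def\ud{{\mathrm d}}

\title{Logarithmic corrections for Bak--Sneppen processes\\ in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Bak--Sneppen process on the four-dimensional lattice in which each step replaces the minimal fitness and $K-1$ others, chosen at random within distance $L$ of it. Four is the predicted upper critical dimension, and simulations have indicated logarithmic corrections to mean-field behaviour there. We determine these corrections for every $K\ge2$ and every sufficiently large fixed $L$. At the threshold $s^*$, an avalanche lasts at least $t$ steps with probability asymptotic to $At^{-1/2}(\log t)^{3/8}$, and visits at least $t$ sites with probability asymptotic to $A't^{-1/2}(\log t)^{3/16}$. We also find the corrections for the mean duration, the correlation length, the probability of an infinite avalanche, and the stationary law of the minimal fitness. The powers of the logarithms do not depend on $K$ or $L$. The proofs follow the moments of an avalanche as its level is raised, and evaluate its self-overlap to leading order.
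\end{abstract}

\section{Introduction}

The evolution model of Bak and Sneppen \cite{bs} is a standard example of `self-organized criticality'. Each site of a large torus carries a fitness in $[0,1]$. At each step the smallest fitness and those at the neighbouring sites are replaced by independent $U[0,1]$ variables. The stretches of time during which the minimum stays below a level $s$ are called $s$-\emph{avalanches}. Two things are expected: the fitnesses settle above a threshold $s^*$, and the $s^*$-avalanches obey power laws \cite{pmb}.

The first of these is now a theorem. Meester and Znamenski \cite{mz1,mz2} reduced it, on the circle, to the equality of certain avalanche thresholds, and H\'enard \cite{h1} recently proved it for the nearest-neighbour model in every dimension. The literature says much less about the second. For the one-dimensional anisotropic model, H\'enard \cite{h2} gives a polynomial lower bound on the critical tail.

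Exact results are available once the topology is removed. The `random neighbour' model was analysed by de Boer \emph{et al.}\ \cite{deboer}. Grinfeld, Knight and Wade \cite{gkw} treated it rigorously within their class of rank-driven processes, which they proposed as a way of imitating the effect of topology by simpler means. This raises the question of what the topology contributes to the critical behaviour. The answer should depend on the dimension, and the value of the upper critical dimension has been disputed: $8$ was proposed in \cite{dmv}, $6$ in \cite{cdvv}, and $4$ in \cite{bp}. In the last of these papers, Boettcher and Paczuski saw signs of logarithmic corrections in four dimensions and conjectured their form in two cases.

In the present paper we determine the critical behaviour in four dimensions for the finite-range version of the random neighbour model. We obtain asymptotic equivalents below and at the threshold, and bounds of matching order above it. We know of no earlier derivation, rigorous or otherwise, of the exponents that appear. Our results agree with one of the forms suggested in \cite{bp} and indicate a correction to the other. The range $L$ must be large, but it is held fixed. The nearest-neighbour model is not covered.

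Our starting point is the hierarchical structure of avalanches, found by Maslov \cite{maslov} and made rigorous in \cite{mz1,mz2}. The plan of following a few moments along a flow, and computing that flow to second order, is taken from Hutchcroft's work on hierarchical and long-range percolation \cite{hu1,hu2}. The new work is the control of the flow for the Bak--Sneppen process. Overlaps can only reduce the correlation functions, so a Nash-type inequality gives sharp $\ell^p$ bounds, and these are enough to evaluate the overlaps themselves. No diagrammatic expansion or field theory is used.

The paper is arranged as follows. Section \ref{warmup} recalls the model without topology. Section \ref{model} defines the finite-range process and states the theorems. Section \ref{open} lists some open problems. Sections \ref{below} and \ref{critical} contain the proofs, and the Appendix, Section \ref{app}, gives a moment bound used in both.

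\section{Warm-up example: Replace the minimum and any others}
\label{warmup}

Consider a finite torus of side $N$. Suppose that each step refreshes the site of minimal fitness and $K-1$ \emph{companion} sites, whose displacements from it are drawn afresh from a fixed distribution. Write $X_t^{(1)}$ for the minimal fitness at time $t$. Starting with all fitnesses above $s$, let $D_N(s)$ be the mean number of steps until this next happens. The following standard observation links avalanches to the equilibrium.

\begin{proposition}
\label{renewal}
For $s\in(0,1)$ and any initial state, $\lim_{t\to\infty}\Pr[X_t^{(1)}>s]=1/D_N(s)$.
\end{proposition}

\begin{proof}
With probability $(1-s)^K$ a step creates no value in $[0,s]$, and it removes one if there is one. Hence the times at which $X_t^{(1)}>s$ are separated by gaps with geometric tails. The values above $s$ play no part during a gap. By translation invariance, these times therefore form a delayed aperiodic renewal process, and the renewal theorem applies.
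\end{proof}

Now let the companions be uniform over the whole system. As $N\to\infty$, an avalanche becomes a Galton--Watson tree with $\mathrm{Bin}(K,s)$ offspring. So $s^*=1/K$, the critical duration has a tail of order $t^{-1/2}$, and the limiting law of the minimum is given by
\begin{equation}
\label{mf}
\lim_{N\to\infty}\lim_{t\to\infty}\Pr[X_t^{(1)}>s]=1-Ks,\qquad s<1/K.
\end{equation}
For $K=2$ this is part of \cite[Theorem 4.5]{gkw}.

The example also shows why four dimensions are special. Just below $s^*$, a large tree has about $(s^*-s)^{-2}$ vertices and height $(s^*-s)^{-1}$. If it is embedded in $\Z^d$ with bounded steps, it spreads over a volume of about $(s^*-s)^{-d/2}$. When $d=4$ its density is the same at every scale, so the effect of overlaps builds up over the scales.

\section{Finite-range processes and logarithmic corrections}
\label{model}

Fix $K\ge2$, and $L\ge1$ with $(2L+1)^4\ge K$. Let $Q_L:=\{-L,\ldots,L\}^4\setminus\{0\}$, and let $\mathcal U$ consist of the origin together with a uniformly random $(K-1)$-element subset of $Q_L$. An \emph{update at $y$} gives independent $U[0,1]$ fitnesses to the sites of $y+\mathcal U$, a new copy of $\mathcal U$ being used each time. On the torus $(\Z/N\Z)^4$, $N>2L$, the process performs at each step an update at the site of minimal fitness. The case $K=2$ is the finite-range form of Example (E2) in \cite{gkw}.

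To define avalanches on $\Z^4$, give every site fitness $1$, update at the origin, and from then on update at the minimum. The \emph{duration} $\eta=\eta_s\in\{1,2,\ldots,\infty\}$ is the number of updates made until all fitnesses exceed $s$. The \emph{range} $\xi=\xi_s$ is the set of sites refreshed by these updates. With $|z|$ the Euclidean norm and $|\xi|$ the cardinality, set
\[
D:=\Exp\,\eta,\qquad \chi:=\Exp|\xi|,\qquad n:=\frac{\Exp[|\xi|^2]}{\chi},\qquad \sigma^2:=\frac1\chi\,\Exp\sum_{z\in\xi}|z|^2 .
\]
Thus $n$ is the typical size of a large avalanche and $\sigma$ is the correlation length. Define
\[
s^*:=\sup\{s\in[0,1):D(s)<\infty\},\qquad \ell(s):=\log\frac1{|s-s^*|}.
\]
Below, $A_1,A_2,\ldots$ are positive finite constants depending on $K$ and $L$. Our first result describes the approach to the threshold.

\begin{theo}
\label{thm1}
For each $K\ge2$ there exists $L_0(K)$ such that the following holds for every $L\ge L_0(K)$. We have $s^*\in(0,1)$ and, as $s\uparrow s^*$,
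\[
\chi\sim\frac{1-s^*}{s^*-s},\qquad
D\sim A_1\frac{\ell^{3/8}}{s^*-s},\qquad
\sigma^2\sim A_2\frac{\ell^{5/16}}{s^*-s},\qquad
n\sim A_3\frac{\ell^{-3/8}}{(s^*-s)^2}.
\]
Moreover,
\begin{equation}
\label{density}
\frac n{\sigma^4}\sim\frac{3\pi^2}{32\log\sigma}.
\end{equation}
\end{theo}

The second result gives the critical avalanche law. It also shows that $s^*$ is the level at which infinite avalanches appear.

\begin{theo}
\label{thm2}
Suppose that $L\ge L_0(K)$. At $s=s^*$, as $t\to\infty$,
\[
\Pr[\eta\ge t]\sim A_4\,t^{-1/2}(\log t)^{3/8},\qquad
\Pr[|\xi|\ge t]\sim A_5\,t^{-1/2}(\log t)^{3/16}.
\]
For all $s>s^*$ sufficiently close to $s^*$,
\[
A_6(s-s^*)\ell^{3/8}\le\Pr[\eta_s=\infty]\le A_7(s-s^*)\ell^{3/8}.
\]
\end{theo}

The third result is the counterpart of (\ref{mf}) for the process on the torus.

\begin{theo}
\label{thm3}
Suppose that $L\ge L_0(K)$. The limit $\lim_{N\to\infty}\lim_{t\to\infty}\Pr[X_t^{(1)}>s]$ exists for each $s\in(0,1)$. It vanishes for $s\ge s^*$, and it is asymptotic to $A_1^{-1}(s^*-s)\ell^{-3/8}$ as $s\uparrow s^*$.
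\end{theo}

\begin{rmk}
Boettcher and Paczuski \cite{bp} observed that the density of an avalanche of radius $R$ appears to decay like $1/\log R$. This agrees with (\ref{density}), where even the constant is independent of $K$ and $L$. They also conjectured that time scales as $R^4/\log R$. For the characteristic duration, Theorem \ref{thm1} and Lemma \ref{limitlaw} give a different power: $\Exp[\eta^2]/\Exp\,\eta\sim A_8\,\sigma^4(\log\sigma)^{-5/8}$.
\end{rmk}

\section{Further remarks and open problems}
\label{open}

\subsubsection*{Nearest neighbours}

We expect the theorems to hold for the nearest-neighbour rule. Large $L$ is used to ensure that the coupling constant $g$ of Section \ref{below} is small to begin with. For the nearest-neighbour rule one would need a separate argument showing that $g$ eventually becomes small, and we do not have one.

\subsubsection*{Fewer than four dimensions}

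This paragraph is heuristic. In dimension $d$ slightly below $4$, our flow equation (\ref{beta}) would become $\dot g/g\approx\frac12(4-d)-\frac83g$, with a fixed point at $g=\frac3{16}(4-d)$. To first order in $4-d$, the duration would then scale as the radius to the power $4-\frac58(4-d)$, and the range as the duration to the power $1-\frac3{32}(4-d)$. At $d=3$ these exponents are $3.375$ and $0.906$. The values measured in \cite{bp} are $3.35$ and $0.905$. Can it be proved that the exponents exist for $d\le3$?

\section{Below the threshold: Proof of Theorem \ref{thm1}}
\label{below}

\subsection{Overview}

In Section \ref{flow} we derive exact equations for three moments of the range. Each contains an overlap term. In Section \ref{hyp} we formulate a hypothesis (H), which says that these terms are small up to some level. Assuming (H), we bound them in Section \ref{apriori} and evaluate them in Section \ref{leading}. In Section \ref{finish} we deduce that (H) never fails, and we integrate the equations.

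\subsection{The avalanche as a Markov process in the level}
\label{flow}

Apply the map $s\mapsto b=-\log(1-s)$, so that new fitnesses are exponential with mean $1$. We index avalanches by $b$, and $b^*$ corresponds to $s^*$. Let $(\tilde\xi,\tilde\eta)$ be an independent copy of $(\xi,\eta)$ at the same level. The next lemma is the avalanche hierarchy of \cite{maslov,mz1}; see also \cite[Proposition 2.1]{h1}.

\begin{lm}
\label{hierarchy}
Almost surely, $\eta_b<\infty$ if and only if $|\xi_b|<\infty$. As $b$ increases, $(\xi_b,\eta_b)$ is a Markov jump process started from $(\mathcal U,1)$. While it is finite, each $y\in\xi_b$ causes at rate $1$ the transition
\[
(\xi,\eta)\mapsto\bigl(\xi\cup(y+\tilde\xi),\ \eta+\tilde\eta\bigr).
\]
The same holds for avalanches on a torus.
\end{lm}

\begin{proof}
Clearly $|\xi|\le K\eta$. While the range has at most $j$ sites, the avalanche ends within $j$ further steps with probability at least $\re^{-bKj}$. This gives the first claim.

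Run a $b$-avalanche without revealing the values that exceed $b$. When it ends, the fitnesses on $\xi_b$ exceed $b$ by independent unit exponentials. Suppose that the least of them is $b'$, at the site $y$. The steps taken until all fitnesses exceed $b'$ use only new randomness, and they form a $b'$-avalanche started at $y$. At its end the fitnesses on the enlarged range exceed $b'$ by independent unit exponentials, and the argument repeats.
\end{proof}

Let $b<b^*$. By Lemma \ref{moments} in the Appendix, all moments of $\eta$ are finite. For any $\varphi$ bounded by a polynomial in $\eta$, we have
\begin{equation}
\label{forward}
\partial_b\Exp\,\varphi(\xi,\eta)=\Exp\sum_{y\in\xi}\bigl[\varphi(\xi\cup(y+\tilde\xi),\eta+\tilde\eta)-\varphi(\xi,\eta)\bigr].
\end{equation}
In particular $\partial_bD=\chi D$. By the same lemma, $r:=\log D$ maps $[0,b^*)$ onto $[0,\infty)$. We use $r$ as our clock, and a dot denotes $\ud/\ud r=\chi^{-1}\partial_b$.

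Write $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ for $\ell^p$ norms and the inner product. Let $\hat f(k):=\sum_zf(z)\re^{\mathrm ik\cdot z}$, and let integrals over $k$ be taken against $\ud^4k/(2\pi)^4$. Allowing repeated points, define
\[
\tau_j(z_1,\ldots,z_j):=\Pr[z_1,\ldots,z_j\in\xi],\qquad\tau:=\tau_1,\qquad m_j:=\Exp[|\xi|^j],\qquad v:=\chi\sigma^2 .
\]
The law of $\xi$ has the symmetries of the lattice, so $\tau$ is even and each $\hat\tau_j$ is real. The indicator of a union is at most the sum of the indicators. Hence (\ref{forward}) gives
\begin{equation}
\label{tree}
\partial_b\tau_j(z)=\sum_{\emptyset\ne I\subseteq\{1,\ldots,j\}}\ \sum_y\tau_{j-|I|+1}(y,z_{I^c})\,\tau_{|I|}(z_I-y)-\Pi_j(z),\qquad\Pi_j\ge0 .
\end{equation}
For example, $\partial_b\tau=\tau*\tau-\Pi_1$ with $\Pi_1(z)=\sum_y\tau_2(y,z)\tau(z-y)$. In terms of the overlap $J_y:=|\xi\cap(y+\tilde\xi)|$,
\begin{equation}
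\label{defect}
\|\Pi_j\|_1=\Exp\sum_{y\in\xi}\bigl[(|\xi|+|\tilde\xi|)^j-(|\xi|+|\tilde\xi|-J_y)^j\bigr].
\end{equation}
Let $\xi^w:=\{y\in\xi:y+w\in\xi\}$, and set
\begin{gather*}
F(w):=\Exp|\xi^w|,\qquad F_1(w):=\Exp[|\xi||\xi^w|],\qquad F_2(w):=\Exp\sum_{y\in\xi^w}|y|^2,\\
H(w):=\Exp[|\xi|\1\{w\in\xi\}],\qquad B:=\Exp\sum_{y\in\xi}J_y^2 .
\end{gather*}
Summing (\ref{tree}), and using that $\tau_2(y,z)\tau(z-y)$ is symmetric in $y$ and $z$, we obtain
\begin{equation}
\label{three}
\dot\chi/\chi=1-\omega_1,\qquad\dot v/v=2-\omega_2,\qquad\dot m_2/m_2=3-\omega_3,
\end{equation}
where
\begin{equation}
\label{omega}
\omega_1=\frac{\langle\tau,F\rangle}{\chi^2},\qquad
\omega_2=\frac{\langle\tau,F_2\rangle}{\chi v},\qquad
\omega_3=\frac{\|\Pi_2\|_1}{\chi m_2}=\frac{2\langle\tau,F_1\rangle+2\langle H,F\rangle-B}{\chi m_2}.
\end{equation}
All three are non-negative. Also $\omega_1,\omega_2\le1$, because $F\le\chi$ and $F_2\le v$. Put $\Omega:=\omega_1+\omega_2+\omega_3$. Let $\omega_0:=\omega_1-1/\chi$, which is the contribution of $w\ne0$ to $\omega_1$. Our \emph{coupling constant} is
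\begin{equation}
\label{gdef}
g:=\frac{2n}{\pi^2\sigma^4}=\frac{2\chi m_2}{\pi^2v^2},\qquad\text{so that}\qquad\dot g/g=-\omega_1+2\omega_2-\omega_3 .
\end{equation}

\subsection{The hypothesis (H)}
\label{hyp}

For $\delta\in(0,0.01]$ and $R<\infty$, consider the following condition.
\begin{itemize}
\item[(H)] For all $r\in[0,R]$, we have $\omega_0\le\delta$ and $\Omega\le\delta+6\re^{-r}$.
\end{itemize}

\begin{lm}
\label{initial}
Fix $r_0<\infty$ and $\delta>0$. If $L$ is large enough, then $\omega_0\le\delta/2$ and $\Omega\le\delta/2+6\re^{-r}$ on $[0,r_0]$.
\end{lm}

\begin{proof}
On $[0,r_0]$ we have $D\le\re^{r_0}$ and $b\le r_0$. So Lemma \ref{moments} bounds each moment of $\eta$ uniformly in $L$. A site $w\ne0$ can enter the range only as a companion. Hence $\tau(w)\le(K-1)D/|Q_L|$, and $H(w)\le(m_2\tau(w))^{1/2}$. Also $|\xi|\le K\eta$, $|y|\le2L\eta$ for $y\in\xi$, and $v$ is at least a constant times $L^2$. It follows that the terms with $w\ne0$ in the inner products of (\ref{omega}) contribute $O(L^{-2})$ to each $\omega_i$.

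Since $\tau(0)=1$, $F(0)=H(0)=\chi$, $F_1(0)=m_2$ and $F_2(0)=v$, the terms with $w=0$ contribute at most $6/\chi$ to $\Omega$. Finally, $\dot\chi=\chi-1-\chi\omega_0$ and $\chi(0)=K$. So $\chi=1+(K-1)\re^r+O(L^{-2})\ge\re^r$ for large $L$.
\end{proof}

In Sections \ref{apriori} and \ref{leading} we assume (H) and work on $[0,R]$. The constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on $K$, and constants $C_j$ depend also on $j$. None depends on $L$, $R$ or $\delta$. We take $\delta$ small, and $L$ large, in terms of $K$.

Say that a positive function $U$ has \emph{rate at least $a$} if $U(u)\le C\re^{-a(r-u)}U(r)$ whenever $0\le u\le r\le R$, and define \emph{rate at most $a$} by the reverse comparison. By (\ref{three}) and (H), the functions $\chi,\sigma^2,n,m_2$ have rates within $0.01$ of $1,1,2,3$ respectively. We use Gronwall's inequality in the following form.
\begin{itemize}
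\item[(G)] If $\dot Z\le aZ+CU$, $Z(0)\le CU(0)$, and $U$ has rate at least $a'>a$, then $Z\le C'U$.
\end{itemize}
The same holds when the differential inequality is given in its integrated form.

\subsection{Bounds on the overlaps}
\label{apriori}

\begin{lm}
\label{higher}
For every $j\ge1$,
\begin{gather*}
m_j\le C_j\chi n^{j-1},\qquad\sum_z|z|^j\tau(z)\le C_j\chi\sigma^j,\qquad\Exp\Bigl[|\xi|\sum_{y\in\xi}|y|^j\Bigr]\le C_jm_2\sigma^j,\\
\|\Pi_j\|_1\le C_j\chi^2n^{j-1}\omega_1^{1/2}.
\end{gather*}
\end{lm}

\begin{proof}
For $j\ge2$, summing (\ref{tree}) gives
\begin{equation}
\label{mj}
\dot m_j=(j+1)m_j+\frac1\chi\sum_{i=2}^{j-1}\binom jim_im_{j-i+1}-\frac{\|\Pi_j\|_1}\chi .
\end{equation}
For $j\ge3$ the function $\chi n^{j-1}$ has rate at least $0.99+1.99(j-1)>j+1$. The first bound follows from (G) by induction.

For even $j$, let $v_j$ be the $j$th moment of the first coordinate under $\tau$. As $\partial_b\tau\le\tau*\tau$, we have $\dot v_j\le2v_j+\chi^{-1}\sum_i\binom jiv_iv_{j-i}$, the sum being over even $i\in[2,j-2]$. For $j\ge4$, $\chi\sigma^j$ has rate at least $2.9$, and $\sigma(0)$ is of order $L$. So (G) and induction give the second bound for even $j$. The Cauchy--Schwarz inequality gives it for odd $j$, and also gives the third bound.

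Finally, $\|\Pi_j\|_1\le j\,\Exp\sum_{y\in\xi}(|\xi|+|\tilde\xi|)^{j-1}J_y$ by (\ref{defect}). Apply Cauchy--Schwarz, using $\Exp\sum_{y\in\xi}J_y=\chi^2\omega_1$ and $J_y\le|\tilde\xi|$.
\end{proof}

Put
\[
\rho(k):=\frac{\hat\tau(k)}\chi,\qquad x(k):=\frac{\sigma^2|k|^2}8,\qquad h(k):=\frac1{1+x(k)} .
\]
Lattice symmetry and Lemma \ref{higher} give $\rho=1-x+O(x^2)$. The term $y=z$ in $\Pi_1(z)$ equals $\tau(z)$, and the other terms have total mass $\chi^2\omega_0$. Therefore
\begin{equation}
\label{rho}
|\dot\rho-\rho^2+\rho|\le2\omega_0,\qquad\dot x=(1+\omega_1-\omega_2)x\in[0,2x].
\end{equation}

\begin{lm}
\label{decay}
There exists $c_1\in(0,1/2]$, depending only on $K$, such that for $k\in[-\pi,\pi]^4$,
\[
|\rho(k)|\le Cx(k)^{-c_1/2}+\re^{-c_1r}+2\int_0^r\re^{-c_1(r-u)}\omega_0(u)\,\ud u .
\]
\end{lm}

\begin{proof}
Choose $x_1>0$ so that $1-\rho\ge x/2$ whenever $x\le x_1$. Fix $k$. The claim is trivial while $x<x_1$, so let $u_0$ be the first time at which $x\ge x_1$.

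At $r=0$, the standard estimate for the uniform law on $Q_L$ gives $1-\rho\ge c\min(1,L^2|k|^2)$. So whether or not $u_0=0$, we have $\rho\le1-c_1$ at time $u_0$, for a suitable $c_1$. If $2\delta<c_1(1-c_1)$, then (\ref{rho}) shows that this inequality persists. Hence $\frac{\ud}{\ud r}|\rho|\le-c_1|\rho|+2\omega_0$ almost everywhere after $u_0$. Integrate from $u_0$ to $r$. If $u_0>0$, use also that $\re^{-(r-u_0)}\le(x_1/x)^{1/2}$, by (\ref{rho}).
\end{proof}

We measure densities in units of
\[
\mu:=\sigma^{-4}+\re^{-2.1r}.
\]
The second term allows for the atom of $\tau$ at the origin. Note that $\mu(0)\ge1$, and that $1/\mu$ has rate at most $2.1$. We claim the Nash-type inequality
\begin{equation}
\label{nash}
\langle f,\tau*f\rangle\le\chi\bigl(\tfrac18\|f\|_2^2+C\mu\|f\|_1^2\bigr),\qquad f\in\ell^1(\Z^4).
\end{equation}
Indeed, if $\delta$ is small and $r$ exceeds some constant, Lemma \ref{decay} shows that $|\rho|\le1/8$ outside a set of volume $C\sigma^{-4}$, and (\ref{nash}) follows from Parseval's identity. For bounded $r$ we have $\mu\ge c$, and (\ref{nash}) is trivial.

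Write $U_G:=m_2,\ nm_2,\ \sigma^2m_2$ for $G=F,\ F_1,\ F_2$ respectively.

\begin{lm}
\label{norms}
The following bounds hold.
\begin{itemize}
\item[(a)] $\|\tau\|_p\le C\chi\mu^{1-1/p}$ for $1\le p\le3/2$.
\item[(b)] $\|F\|_p+\|H\|_p\le Cm_2\mu^{1-1/p}$ for $1\le p\le6$.
\item[(c)] $\|G\|_4\le CU_G\mu^{3/4}$ for $G\in\{F,F_1,F_2\}$.
\item[(d)] $\Omega\le Cn\mu$ and $B\le C\chi m_2(n\mu)^{3/2}$.
\end{itemize}
\end{lm}

\begin{proof}
In each use of (G) below, the initial bound holds because $\|f\|_p\le\|f\|_1$ and $\mu(0)\ge1$.

(a) Let $Z:=\|\tau*\tau\|_2^2$. Since $\partial_b\tau\le\tau*\tau$, we have $\partial_bZ\le4\langle\tau*\tau,\tau*\tau*\tau\rangle$. So (\ref{nash}) gives $\dot Z\le\frac12Z+C\chi^4\mu$. The rate of $\chi^4\mu$ is at least $1.8$, whence $Z\le C\chi^4\mu$. Interpolation with $\ell^1$ gives $\|\tau*\tau\|_{3/2}\le C\chi^2\mu^{1/3}$. Now $\dot\tau\le\tau*\tau/\chi$, and $\chi\mu^{1/3}$ has rate at least $0.29$. Hence $\|\tau\|_{3/2}\le C\chi\mu^{1/3}$, and (a) follows by interpolation.

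(b) Both $F$ and $H$ are marginals of $\tau_2$, of mass $m_2$. By (\ref{tree}), each of them satisfies
\begin{equation}
\label{marginal}
\dot f=f+2\,\tau*f/\chi-e,\qquad e\ge0,\qquad\|e\|_1=\omega_3m_2 .
\end{equation}
Young's inequality gives $\|\tau*f\|_q\le\|\tau\|_{3/2}\|f\|_p$ when $1/q=1/p-1/3$. For $q\le6$, the function $m_2\mu^{1-1/q}$ has rate at least $1.2$. So by (a) and (G), the bound for $p$ implies the bound for $q$. We pass from $1$ to $3/2$, then to $3$, then by interpolation to $2$, and then to $6$.

(c) By H\"older's inequality, $F_2\le F^{9/10}G_*^{1/10}$, where $G_*(w):=\Exp\sum_{y\in\xi^w}|y|^{20}$. Hence $\|F_2\|_4\le\|F\|_6^{9/10}\|G_*\|_1^{1/10}$, and $\|G_*\|_1\le Cm_2\sigma^{20}$ by Lemma \ref{higher}. The same argument applies to $F_1$, using $m_{12}\le Cm_2n^{10}$.

(d) The bound on $\Omega$ follows from (\ref{omega}) and $\langle f,G\rangle\le\|f\|_{4/3}\|G\|_4$.

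To bound $B$ we first estimate $\|\tau_2\|_2$. For $j=2$, the sum in (\ref{tree}) has three terms. They convolve $\tau_2(z_1,z_2)$ with $\tau$ in the variable $z_1$, in the variable $z_2$, and along the diagonal with $z_2-z_1$ fixed. Apply (\ref{nash}) on each slice. The $\ell^1$ norms of the slices are $H(z_2)$, $H(z_1)$ and $F(z_2-z_1)$, so that
\[
\frac{\ud}{\ud r}\|\tau_2\|_2^2\le\tfrac34\|\tau_2\|_2^2+C\mu\bigl(\|H\|_2^2+\|F\|_2^2\bigr)\le\tfrac34\|\tau_2\|_2^2+Cm_2^2\mu^2 .
\]
The rate of $m_2^2\mu^2$ is at least $1.7$, so $\|\tau_2\|_2\le Cm_2\mu$.

Now $B=\langle T,\tau_2\rangle$, where $T(w,w'):=\Exp|\xi^w\cap\xi^{w'}|$. We have $T(w,w')\le F(w)$ and $\sum_{w'}T(w,w')=F_1(w)$. Thus $\|T\|_2^2\le\langle F,F_1\rangle\le Cnm_2^2\mu$, by (b) and (c). The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{The overlaps to leading order}
\label{leading}

Let $c_0:=\min(c_1/2,0.09)$ and
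\[
\eps=\eps(r):=g+\re^{-c_0r}.
\]
Since $n\le C\re^{2.01r}$, we have $n\mu\le C\eps$. By (\ref{gdef}), $|\dot g/g|\le2\Omega$. So if $2\delta\le c_0$, then $1/\eps$ has rate at most $c_0$. Lemmas \ref{norms}(d) and \ref{decay} now give
\begin{equation}
\label{small}
\Omega\le C\eps,\qquad|\rho(k)|\le C\bigl((\sigma|k|)^{-c_1}+\eps\bigr)\quad\text{for }k\in[-\pi,\pi]^4 .
\end{equation}
The aim of this section is the following result.

\begin{proposition}
\label{oneloop}
Under (H),
\[
\omega_1=g+O(\eps^{1+c}),\qquad\omega_2=\tfrac76g+O(\eps^{1+c}),\qquad\omega_3=4g+O(\eps^{1+c}).
\]
\end{proposition}

If $\eps(r)>1$, this follows from (\ref{small}). So we fix $r$ with $\eps=\eps(r)\le1$. The first lemma identifies the low frequencies, and the second shows that the high frequencies can be discarded.

\begin{lm}
\label{low}
For $k\in\R^4$, up to errors $O((1+x(k))^2\eps^c)$,
\[
\frac{\hat\tau}\chi=h,\qquad\frac{\hat F}{m_2}=\frac{\hat H}{m_2}=h^2,\qquad\frac{\hat F_1}{nm_2}=h^2+2h^3,\qquad\frac{\hat F_2}{\sigma^2m_2}=h^2-\frac{h\Delta h}{\sigma^2},
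\]
where $\Delta$ is the Laplacian in $k$.
\end{lm}

\begin{proof}
Let $W:=\frac13\log(1/\eps)$. Then $W\le r$, since $\eps\ge\re^{-c_0r}$. We work on the window $[r-W,r]$, where $\Omega\le C\re^{c_0W}\eps\le C\eps^{0.97}$. For fixed $k,k'$, let $X:=1+\sigma(r)^2(|k|^2+|k'|^2)$.

By (\ref{rho}), $\dot h=h^2-h+O(\Omega)$. So $d_1:=\rho-h$ satisfies $\dot d_1=(\rho+h-1)d_1+O(\Omega)$, with $\rho+h-1\le1$. At the start of the window, $|d_1|\le Cx^2\le CX^2\re^{-1.98W}$. Hence, throughout the window,
\[
|d_1|\le C\re^W\bigl(X^2\re^{-1.98W}+\eps^{0.97}\bigr)\le CX^2\eps^{1/4}.
\]

Next let $\rho_2:=\hat\tau_2(k,k')/m_2$. By (\ref{tree}),
\[
\dot\rho_2=\bigl(\rho(k)+\rho(k')+\rho(k+k')-3\bigr)\rho_2+O(\Omega),
\]
and the coefficient is non-positive. The product $h(k)h(k')h(k+k')$ satisfies the same equation with $h$ in place of $\rho$. At the start of the window, both functions are within $CX^{1/2}\re^{-0.49W}$ of $1$, by Lemma \ref{higher}. Hence, throughout the window,
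\begin{equation}
\label{star}
\hat\tau_2(k,k')/m_2=h(k)h(k')h(k+k')+O(X^2\eps^c).
\end{equation}
This covers $\hat F(k)=\hat\tau_2(-k,k)$ and $\hat H(k)=\hat\tau_2(k,0)$.

Now let $\rho_3:=\hat F_1(k)/(nm_2)=\hat\tau_3(-k,k,0)/(nm_2)$, which is bounded by Lemma \ref{higher}. By (\ref{tree}), (\ref{three}) and the bound on $\Pi_3$,
\[
\dot\rho_3=(2\rho-3)\rho_3+\frac{\hat F}{m_2}+\frac{2\hat F\hat H}{m_2^2}+O(\Omega^{1/2})=(2h-3)\rho_3+h^2+2h^4+O(X^2\eps^c).
\]
The function $h^2+2h^3$ also satisfies the last equation, since
\[
(2h+6h^2)(h^2-h)=(2h-3)(h^2+2h^3)+h^2+2h^4 .
\]
As $2h-3\le-1$, the difference between the two at time $r$ is $O(\re^{-W}+X^2\eps^c)$.

Finally, $\hat F_2(k)=-\Delta\Theta(0)$, where $\Theta(p):=\hat\tau_2(p-k,k)$. By Lemma \ref{higher}, the fourth derivatives of $\Theta$ are $O(m_2\sigma^4)$. So are those of $\Theta_0(p):=m_2h(p)h(p-k)h(k)$. Replace both Laplacians by centred second differences of step $\zeta/\sigma$, with $\zeta\le1$, and apply (\ref{star}). This gives
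\[
|\Delta\Theta(0)-\Delta\Theta_0(0)|\le C\sigma^2m_2\bigl(\zeta^2+\zeta^{-2}(1+x)^2\eps^c\bigr).
\]
Take $\zeta=\eps^{c/4}$. Since $\nabla h(0)=0$ and $\Delta h(0)=-\sigma^2$, we have $-\Delta\Theta_0(0)=m_2(\sigma^2h^2-h\Delta h)$, as required.
\end{proof}

\begin{lm}
\label{shift}
Let $f\in\{\tau,H\}$, $z\in\Z^4$ and $\vartheta:=(|z|/\sigma)^{c_1}+\eps$. Then
\[
\|f(\cdot+z)-f\|_{4/3}\le C\vartheta^{1/8}\|f\|_1\mu^{1/4}.
\]
\end{lm}

\begin{proof}
By (\ref{tree}) and (\ref{marginal}), $\dot f=af+(a+1)\tau*f/\chi-e$, with $\|e\|_1\le\Omega\|f\|_1$. Here $a=0$ for $\tau$ and $a=1$ for $H$. In both cases $\|f\|_1$ has rate at least $a+0.99$. Write $f(r)=f_1+f_2$, where
\[
f_1:=(a+1)\int_0^r\re^{a(r-u)}\frac{\tau*f}\chi(u)\,\ud u,\qquad f_2:=\re^{ar}f(0)-\int_0^r\re^{a(r-u)}e(u)\,\ud u,
\]
the arguments $0$, $u$ and $r$ denoting times.

By (\ref{small}), $\|f_2\|_1\le C\eps\|f\|_1$. Since $\|\tau*f\|_{3/2}\le\|\tau\|_{3/2}\|f\|_1$, Lemma \ref{norms} shows that $f_1$, and hence also $f_2$, has $\ell^{3/2}$ norm at most $C\|f\|_1\mu^{1/3}$. Interpolating, $\|f_2\|_{4/3}\le C\eps^{1/4}\|f\|_1\mu^{1/4}$. This deals with $f_2$.

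For $f_1$, let $\nabla_zf:=f(\cdot+z)-f$ and work at a time $u\le r$. By (\ref{small}), $|1-\re^{\mathrm ik\cdot z}||\hat\tau(k)|\le C\vartheta\chi$ for all $k\in[-\pi,\pi]^4$. The Hausdorff--Young inequality and Lemma \ref{norms} give $\int|\hat\tau|^3\le C\chi^3\mu$ and $\int|\hat f|^4\le C\|f\|_1^4\mu$. Therefore
\[
\|\nabla_z(\tau*f)\|_2\le\Bigl(C\vartheta\chi\int|\hat\tau|^3\Bigr)^{1/4}\Bigl(\int|\hat f|^4\Bigr)^{1/4}\le C\vartheta^{1/4}\chi\|f\|_1\mu^{1/2}.
\]
Interpolation with $\ell^1$ yields $\|\nabla_z(\tau*f)\|_{4/3}\le C\vartheta^{1/8}\chi\|f\|_1\mu^{1/4}$. Now $1/\vartheta$ has rate at most $1$, while $\|f\|_1\mu^{1/4}$ has rate at least $a+0.46>a+\frac18$. Integrating over $u$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{oneloop}.]
Let $(f,G)$ be one of the pairs $(\tau,F)$, $(\tau,F_1)$, $(\tau,F_2)$, $(H,F)$. Set $\Lambda:=\eps^{-a}/\sigma$, for a small constant $a>0$. Since $\eps\ge\re^{-c_0r}$ and $\sigma\ge cL\re^{0.49r}$, we have $\Lambda\le\pi$ for large $L$. Let $\phi$ be the Fej\'er kernel, defined by $\hat\phi(k)=\prod_{i=1}^4(1-|k_i|/\Lambda)_+$ on $[-\pi,\pi]^4$. It is a probability mass function, and $\sum_z|z|^p\phi(z)\le C\Lambda^{-p}$ for $0\le p\le1/2$.

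By Lemma \ref{shift}, $\|f-\phi*f\|_{4/3}\le C\eps^c\|f\|_1\mu^{1/4}$. Together with Lemma \ref{norms}(c), this gives
\[
\frac{\langle f,G\rangle}{\|f\|_1U_G}=\int\hat\phi\,\frac{\hat f}{\|f\|_1}\,\frac{\hat G}{U_G}+O(\mu\eps^c).
\]
The support of $\hat\phi$ has volume $O(\eps^{-4a}\sigma^{-4})$, and on it $1+x\le C\eps^{-2a}$. So if $a$ is small enough, substituting the formulae of Lemma \ref{low} costs $O(\sigma^{-4}\eps^c)$. The resulting integrand is $\hat\phi$ times a function bounded by $Ch^3$. Removing $\hat\phi$ and integrating over all of $\R^4$ therefore costs
\[
C\int_{\R^4}\min(1,|k|/\Lambda)\,h^3\le C\sigma^{-4}\eps^a .
\]

It remains to evaluate the integrals. For $j\ge3$,
\[
I_j:=\int_{\R^4}h^j=\frac4{\pi^2\sigma^4}\int_0^\infty\frac{x\,\ud x}{(1+x)^j}=\frac4{\pi^2\sigma^4(j-1)(j-2)} .
\]
Thus $nI_3=g$, $nI_4=g/3$ and $nI_5=g/6$. Also $|\nabla h|^2=\frac12\sigma^2xh^4$ and $xh=1-h$, so
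\[
-\int h^2\Delta h=2\int h|\nabla h|^2=\sigma^2(I_4-I_5).
\]
Substitute into (\ref{omega}), use $n\mu\le C\eps$, and discard $B$ by Lemma \ref{norms}(d). Up to errors $O(\eps^{1+c})$, we obtain
\[
\omega_1=nI_3=g,\qquad\omega_2=n(I_3+I_4-I_5)=\tfrac76g,\qquad\omega_3=2n(I_3+2I_4)+2nI_4=4g .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
\label{finish}

Fix $\delta=\delta(K)$ as required above. Under (H), equation (\ref{gdef}) and Proposition \ref{oneloop} give
\begin{equation}
\label{beta}
\dot g/g=-\tfrac83g+O\bigl(g^{1+c}+\re^{-c_0r}\bigr).
\end{equation}
So as long as $g$ is below a certain constant,
\begin{equation}
\label{sandwich}
-3g-C\re^{-c_0r}\le\dot g/g\le-2g+C\re^{-c_0r}.
\end{equation}
Since $g(0)\le CL^{-4}$, it follows that for large $L$ we have $g\le CL^{-4}$ on all of $[0,R]$. Then (\ref{small}) gives $\omega_0\le\Omega\le C_*(L^{-4}+\re^{-c_0r})$, with $C_*$ depending only on $K$.

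Choose $r_0$ with $C_*\re^{-c_0r_0}\le\delta/4$. Then take $L$ so large that $C_*L^{-4}\le\delta/4$ and Lemma \ref{initial} applies. That lemma gives (H) for $R=r_0$. Moreover, whenever (H) holds on $[0,R]$, we have shown that it holds there with $\delta/2$ in place of $\delta$. By continuity, (H) holds for every $R$.

From now on, constants may depend on $L$. Let $E(r):=\exp(C\int_0^r\re^{-c_0u}\ud u)$, a bounded function. By (\ref{sandwich}), $E/g$ has derivative at least $2$, and $1/(Eg)$ has derivative at most $3$. So $g$ is of exact order $1/r$. Then (\ref{beta}) gives $\frac{\ud}{\ud r}(1/g)=\frac83+O(r^{-c})$, whence
\[
g=\frac3{8r}+O(r^{-1-c}).
\]
By Proposition \ref{oneloop}, $\omega_1,\omega_2,\omega_3$ differ from $\frac3{8r},\frac7{16r},\frac3{2r}$ by integrable functions. Integrating (\ref{three}), we find positive constants $a_1,a_2,a_3$ with
\begin{equation}
\label{asymp}
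D=\re^r,\qquad\chi\sim a_1\re^rr^{-3/8},\qquad v\sim a_2\re^{2r}r^{-7/16},\qquad m_2\sim a_3\re^{3r}r^{-3/2}.
\end{equation}
Hence $b^*-b=\int_r^\infty\ud u/\chi(u)\sim1/\chi$. In particular $b^*<\infty$, and $b^*>0$ by Lemma \ref{moments}. Finally, $s^*-s\sim(1-s^*)(b^*-b)$ and $r\sim\ell\sim2\log\sigma$. All the assertions now follow from (\ref{asymp}) and $g\sim\frac3{8r}$. \qed

\section{At the threshold: Proofs of Theorems \ref{thm2} and \ref{thm3}}
\label{critical}

\subsection{Overview}

Fix $L\ge L_0(K)$. For any level $b$ and $\lambda,\lambda'\ge0$, define
\[
M(b;\lambda,\lambda'):=1-\Exp\bigl[\re^{-\lambda|\xi_b|-\lambda'\eta_b}\1\{\eta_b<\infty\}\bigr],
\]
and for $b<b^*$ let $n_\eta:=nD/\chi$. We find the asymptotics of $M$ below the threshold and transfer them to $b\ge b^*$ along characteristics.

\subsection{The Laplace transform}

\begin{lm}
\label{limitlaw}
As $b\uparrow b^*$, we have $\Exp[\eta^2]/D\sim n_\eta$ and, locally uniformly in $z,z'\ge0$,
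\[
\frac n\chi\,M\Bigl(b;\frac zn,\frac{z'}{n_\eta}\Bigr)\to\sqrt{1+2(z+z')}-1 .
\]
\end{lm}

\begin{proof}
Let $\bar m_j:=m_j/(\chi n^{j-1})$, so that $\bar m_1=\bar m_2=1$. By (\ref{mj}) and Lemma \ref{higher}, for $j\ge3$,
\[
\frac{\ud\bar m_j}{\ud r}=-(j-2)\bar m_j+\sum_{i=2}^{j-1}\binom ji\bar m_i\bar m_{j-i+1}+o(1).
\]
By induction each $\bar m_j$ converges, and the limits solve the stationary recursion. That recursion says that $\Phi(z):=\sum_{j\ge1}(-1)^{j-1}(\lim\bar m_j)z^j/j!$ satisfies $2z\Phi'-\Phi=\Phi\Phi'$. Its solution with the given first two coefficients is $\sqrt{1+2z}-1$, so $\bar m_j\to(2j-3)!!$.

Let $S:=|\xi|/n$. We have shown that under the law biased by $|\xi|$, the moments of $S$ converge to those of the square of a standard normal variable. This limit is determined by its moments, so
\begin{equation}
\label{rangelimit}
\frac n\chi\,\Exp[1-\re^{-zS}]=\int_0^z\frac{\Exp[|\xi|\re^{-uS}]}\chi\,\ud u\to\int_0^z\frac{\ud u}{\sqrt{1+2u}}=\sqrt{1+2z}-1 .
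\end{equation}

Next we show that $S':=\eta/n_\eta$ is close to $S$. By (\ref{forward}),
\begin{align*}
\partial_b\Exp[|\xi|\eta]&=Dm_2+2\chi\,\Exp[|\xi|\eta]-\Exp\sum_{y\in\xi}(\eta+\tilde\eta)J_y,\\
\partial_b\Exp[\eta^2]&=2D\,\Exp[|\xi|\eta]+\chi\,\Exp[\eta^2].
\end{align*}
Put $\alpha:=(n/\chi)\Exp[SS']$ and $\beta:=(n/\chi)\Exp[S'^2]$. Then
\[
\dot\alpha=1-(1+o(1))\alpha-e,\qquad\dot\beta=2\alpha-(2+o(1))\beta,\qquad e:=\frac{\Exp\sum_{y\in\xi}(\eta+\tilde\eta)J_y}{Dm_2}\ge0 .
\]
In particular $\alpha$ and $\beta$ are bounded.

Let $\Gamma$ and $\tilde\Gamma$ be the conditional means of $\sum_{y\in\xi}J_y$ given $(\xi,\eta)$ and given $(\tilde\xi,\tilde\eta)$ respectively. Then $\Gamma\le\chi|\xi|$ and $\tilde\Gamma\le\chi|\tilde\xi|$, so by Lemma \ref{norms},
\[
\Exp[\Gamma^2+\tilde\Gamma^2]\le\chi\bigl(\langle\tau,F_1\rangle+\langle H,F\rangle\bigr)\le C\chi^2m_2\eps .
\]
By Cauchy--Schwarz, $e\le C(\beta\eps)^{1/2}\to0$. Hence $\alpha,\beta\to1$. The first claim is the statement $\beta\to1$. Also $\Exp[(S-S')^2]=(\chi/n)(1-2\alpha+\beta)=o(\chi/n)$.

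Finally, $\Exp S=\Exp S'$, and $\Psi(u):=u-1+\re^{-u}$ satisfies $|\Psi(u)-\Psi(u')|\le|u-u'|(u+u')$. Therefore
\[
\bigl|\Exp\,\re^{-zS-z'S'}-\Exp\,\re^{-(z+z')S}\bigr|\le C_{z,z'}\Exp\bigl[|S-S'|(S+S')\bigr]=o(\chi/n).
\]
Combine this with (\ref{rangelimit}). The convergence is locally uniform by monotonicity.
\end{proof}

The next lemma rests on an inequality of Burgers type, as used for percolation by Aizenman and Barsky \cite{ab}. An inequality in the opposite direction is the main tool of \cite{h1}.

\begin{lm}
\label{char}
Let $b<b'$ be any two levels and $M_*:=M(b';\lambda,\lambda')$. Then
\[
M(b;\lambda,\lambda')\le M_*\le M\bigl(b;\lambda+(b'-b)M_*,\lambda'\bigr).
\]
\end{lm}

\begin{proof}
The first inequality is monotonicity in the level. For the second we may assume $\lambda>0$, by continuity. Let $\varphi:=\re^{-\lambda|\xi|-\lambda'\eta}$. Since $|\xi|\varphi$ is bounded, (\ref{forward}) holds for $\varphi$ at every level: stop the process when $|\xi|$ reaches $j$, and let $j\to\infty$. Bounding $|(y+\tilde\xi)\setminus\xi|$ by $|\tilde\xi|$ gives $\partial_bM\le M\,\partial_\lambda M$.

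Hence $\psi(u):=M(u;\lambda+(b'-u)M_*,\lambda')-M_*$ satisfies $\psi'\le\psi\,\partial_\lambda M$. As $\psi(b')=0$, we cannot have $\psi(b)<0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm2} and \ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm2}.]
Let $b\uparrow b^*$, and take $b':=b+\kappa(b^*-b)$ with $\kappa\in\{1,2\}$. Then $(b'-b)\chi\to\kappa$. Fix $z,z'\ge0$ and put $Y:=(n/\chi)M(b';z/n,z'/n_\eta)$. By Lemma \ref{char}, the inequality
\[
y\le\frac n\chi\,M\Bigl(b;\frac{z+(b'-b)\chi\,y}n,\frac{z'}{n_\eta}\Bigr)
\]
holds for $y=Y$. The right-hand side is concave and non-negative in $y$, so the inequality holds for all $y\in[0,Y]$. By Lemma \ref{limitlaw}, every positive $y<\limsup Y$ therefore satisfies
\begin{equation}
\label{quad}
y^2+2y\le2(z+z')+2\kappa y .
\end{equation}

Take $\kappa=1$, so that $b'=b^*$. Then (\ref{quad}) and the first inequality of Lemma \ref{char} give
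\begin{equation}
\label{squeeze}
\sqrt{1+2(z+z')}-1\le\liminf Y\le\limsup Y\le\sqrt{2(z+z')} .
\end{equation}
The case $z=z'=0$ shows that $\eta_{b^*}<\infty$ a.s. By (\ref{asymp}), there are constants $a_4,a_5>0$ with
\[
\chi/n\sim a_4\,n^{-1/2}(\log n)^{3/16}\sim a_5\,n_\eta^{-1/2}(\log n_\eta)^{3/8}.
\]
Fix $z>0$, take $z'=0$, and for small $\lambda$ choose $b$ with $n=z/\lambda$. By (\ref{squeeze}), all limit points as $\lambda\downarrow0$ of
\[
\frac{M(b^*;\lambda,0)}{a_4\lambda^{1/2}(\log(1/\lambda))^{3/16}}
\]
lie between $(\sqrt{1+2z}-1)/\sqrt z$ and $\sqrt2$. Letting $z\to\infty$ shows that this ratio tends to $\sqrt2$. In the same way, $M(b^*;0,\lambda)\sim\sqrt2\,a_5\lambda^{1/2}(\log(1/\lambda))^{3/8}$.

Karamata's Tauberian theorem \cite[Corollary 8.1.7]{bgt} states that if $V\ge0$ and $1-\Exp\,\re^{-\lambda V}\sim\lambda^{1/2}l(1/\lambda)$ as $\lambda\downarrow0$, with $l$ slowly varying, then $\Pr[V>t]\sim(\pi t)^{-1/2}l(t)$. This gives the two critical tails.

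Now let $\Delta b:=b^*-b$ and $\theta:=\Pr[\eta_{b^*+\Delta b}=\infty]$. Taking $\kappa=2$ and $z=z'=0$ in (\ref{quad}) gives $\theta\le(2+o(1))\chi/n$. By Theorem \ref{thm1}, this is of order $\Delta b\,(\log(1/\Delta b))^{3/8}$.

For the lower bound we use a doubling argument, as in \cite{mz1,h2}. Let $p(t):=\Pr[|\xi_{b^*}|\ge t]$. At levels above $b^*$, a range of size at least $t$ receives an avalanche of size at least $2t$ at rate at least $tp(2t)$, by Lemma \ref{hierarchy}. So, starting from size at least $t$, the expected further increase of the level before the range becomes infinite is at most
\[
\sum_{j\ge0}\frac1{2^jt\,p(2^{j+1}t)}\le\frac C{tp(t)} .
\]
Let $t$ be the least positive integer for which the right-hand side is at most $\Delta b/2$. By Markov's inequality, $\theta\ge p(t)/2$. Now $tp(t)$ is of order $1/\Delta b$, and $tp(t)^2$ is of order $(\log t)^{3/8}$. So $p(t)$ is of order $\Delta b\,(\log(1/\Delta b))^{3/8}$, as required.
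\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}.]
By Proposition \ref{renewal} and Theorem \ref{thm1}, it suffices to show that $D_N(b)\to D(b)$ in $[1,\infty]$ for each $b$. The avalanches on the torus and on $\Z^4$ can be coupled to agree for all steps before time $N/(2L)$. Hence $\liminf_ND_N(b)\ge D(b)$, which settles the case $b\ge b^*$.

Suppose that $b<b^*$. The function $D_N$ is continuous and increasing. Let $b_N$ be the largest level in $[0,b]$ with $D_N(b_N)\le D(b)+1$. By Lemma \ref{moments}, the duration on the torus at level $b_N$ has second moment bounded uniformly in $N$. The coupling then gives $D_N(b_N)\le D(b)+O(1/N)$. So $b_N=b$ for large $N$, and $\limsup_ND_N(b)\le D(b)$.
\end{proof}

\section{Appendix: Moments of the duration}
\label{app}

The following estimate holds for all $K$ and $L$, and relies only on Lemma \ref{hierarchy}.

\begin{lm}
\label{moments}
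On $\Z^4$ or on a torus, $\Exp[\eta_b^j]\le\exp\{C_jbD(b)\}$ for all $j\ge1$, where $C_j$ depends only on $j$ and $K$. On $\Z^4$ we have $b^*>0$, equation (\ref{forward}) holds with continuous right-hand side for $b<b^*$, and $D(b)\to\infty$ as $b\uparrow b^*$.
\end{lm}

\begin{proof}
Fix an integer $t$ and let $e_j(b):=\Exp[(\eta_b\wedge t)^j]$. Until $\eta$ reaches $t$, jumps occur at rate $|\xi|\le K\eta\le Kt$, so $e_j$ is Lipschitz in $b$. Using $u((u+u')^j-u^j)\le C_j(u^ju'+uu'^j)$ for $u,u'\ge0$, we obtain
\begin{equation}
\label{trunc}
\partial_be_j\le C_je_1e_j .
\end{equation}
Since $e_1\le D$ and $e_j(0)=1$, the first claim follows on letting $t\to\infty$.

For $j=1$, (\ref{trunc}) shows that a bound on $e_1$ at one level, uniform in $t$, extends to a slightly higher level. This gives $b^*>0$. It also shows that $D$ is unbounded on $[0,b^*)$ if $b^*<\infty$.

To prove (\ref{forward}), apply the compensation formula to the process stopped when $\eta$ reaches $t$, and let $t\to\infty$ by dominated convergence. The right-hand side is continuous because there is a.s.\ no jump at a fixed level. Finally, if $b^*=\infty$, then $\partial_bD=\chi D\ge KD$ shows again that $D\to\infty$.
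\end{proof}

\end{document}
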